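\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\def\ep{\varepsilon}
\def\E{\mathbb E}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\cE{\mathcal E}
\def\cM{\mathcal M}
\def\one{\mathbf 1}
\def\newstep#1{\par\vskip6pt\noindent{\it #1.\/ }}

\begin{document}

\title[Gibbs measures on rhombus tilings]{Gibbs measures on rhombus
tilings of the plane are translation invariant or asymptotically frozen}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The distribution of the rhombi far from the boundary of a uniformly
random rhombus tiling is described by a Gibbs measure. Without assuming
translation invariance or an asymptotic slope, we prove that an
extremal Gibbs measure is one of Kenyon's translation invariant
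measures, or a single rigid tiling, or else is frozen on all large
scales and has a crease. In particular, every Gibbs measure with a
positive density of flips is translation invariant. We also show, for
arbitrary regions, that local limits are rigid wherever the limit shape
is differentiable and not liquid, including on the arctic boundary.
\end{abstract}

\maketitle

\section{Introduction}

Let $e_1,e_2,e_3$ be unit vectors with sum zero, and consider the
triangular lattice which they span. A \emph{rhombus} is the union of two
unit triangles with a common edge, and this edge is its
\emph{diagonal}. Choose a rhombus tiling of a large region uniformly at
random. How are the rhombi distributed near a vertex which is far from
the boundary?

For certain rhombi near the center of a hexagon, Fulmek and
Krattenthaler \cite{FK} found exact formulas (see \cite{Scho} for the
latest work in this line). Their formulas supported a conjecture of
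Cohn, Larsen and Propp \cite{CLP}, whose nonsmooth behaviour at the
arctic boundary they singled out as a difficulty. The asymptotic
question for the hexagon was settled in \cite{BKMM}. For general regions
there is a limit shape \cite{CKP}, and Aggarwal \cite{Agg} determined
the local distribution at every point where this shape is liquid. At the
arctic boundary, precise results are available for generic polygons
\cite{AH,HYZ}.

If nothing is assumed about the region, then the question is one about
\emph{Gibbs measures}. These are the probability measures on tilings of
the plane under which, given the rhombi outside a finite region, all
tilings of that region are equally likely. Every local limit at vertices
receding from the boundary is a Gibbs measure. Every Gibbs measure is a
mixture of \emph{extremal} (that is, tail trivial) ones, and every
extremal one is such a local limit \cite[Ch.~7]{Geo}. Sheffield
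\cite{She} classified the translation invariant Gibbs measures in which
all three kinds of rhombi occur. For the planar Ising model, the theorem
of Aizenman \cite{Aiz} and Higuchi \cite{Hig} says that translation
invariance is automatic. For rhombus tilings this is false. We show that
it can fail only for measures which are frozen on large scales.

We need some notation. The \emph{height function} $h$ of a tiling is
defined, up to a constant, by $h(p+e_i)-h(p)=-2$ if the edge from $p$ to
$p+e_i$ is a diagonal, and $h(p+e_i)-h(p)=1$ otherwise. We extend it
linearly to the triangles. It is then \emph{admissible}, meaning that it
is Lipschitz with gradient almost everywhere in the triangle
$$\Delta=\{s\in\R^2: s\cdot e_i\le1\text{ for }i=1,2,3\}.$$
An admissible function is \emph{frozen} if its gradient lies in
$\partial\Delta$ almost everywhere. An example is the \emph{star} $u^*$,
which is given on six sectors of $60^\circ$ by
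$$u^*(\alpha e_i-\beta e_j)=\alpha-\beta\qquad(\alpha,\beta\ge0,\ i\ne j).$$
We write $\ell_s(x)=s\cdot x$ and $f^\rho(x)=(f(\rho x)-f(0))/\rho$.
Convergence of functions always means locally uniform convergence. A
\emph{blow-down} of $f$ is a limit of $f^\rho$ along a sequence
$\rho\to\infty$. A vertex is \emph{flippable} if exactly three rhombi
meet there, and a tiling is \emph{rigid} if it has no flippable vertex.
For $s$ in the interior $\Delta^\circ$, we denote by $\mu_s$ the ergodic
translation invariant Gibbs measure with mean height $\ell_s$. It is
given by explicit determinants \cite{Ken,KOS}.

\begin{thm}\label{thm:main}
Let $\mu$ be an extremal Gibbs measure on rhombus tilings of the plane.
Then exactly one of the following holds.
\begin{enumerate}
\item[(i)] $\mu=\mu_s$ for some $s\in\Delta^\circ$.
\item[(ii)] $\mu$ is the point mass at a rigid tiling.
\item[(iii)] $\mu$ is neither translation invariant nor a point mass.
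Almost surely, every blow-down of the height function is frozen, and
agrees with the star on two adjacent sectors.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:AH}
If, under a Gibbs measure, the flippable vertices almost surely have
positive upper density, then the measure is a mixture of the measures
$\mu_s$. In particular, it is translation invariant.
\end{cor}

The third case does occur, and the hexagon itself is an instance.

\begin{prop}\label{prop:hex}
For all positive integers $a,b,c$, the uniform distribution on the
tilings of a hexagon with side lengths $a,b,c,a,b,c$ extends to an
extremal Gibbs measure whose only blow-down is the star.
\end{prop}

Our second theorem concerns finite regions. Let $H_R$ be the regular
lattice hexagon of side $R$ centered at the origin. Let $\cM_R$ be the
set of uniform distributions on height functions on $H_R$ with
prescribed values on $\partial H_R$. (Rhombi are allowed to stick out of
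$H_R$.)

\begin{thm}\label{thm:arctic}
For every $\ep>0$ there is $\delta>0$ with the following property. Let
$R\ge1/\delta$, and let $P\in\cM_R$ have boundary values within
$\delta R$ of $\ell_s$ for some $s\in\partial\Delta$. Then the origin is
flippable with probability less than $\ep$.
\end{thm}

\begin{cor}\label{cor:arctic}
Let $D_k$ be simply connected regions which, scaled by $1/k$, converge
to a domain on which their uniformly random tilings have the limit shape
$u$. Let $x$ be an interior point at which $u$ is differentiable with
$\nabla u(x)\in\partial\Delta$, and let $p_k$ be vertices with
$p_k/k\to x$. Then every local limit of the tilings around $p_k$ is
concentrated on rigid tilings.
\end{cor}

If instead $\nabla u(x)\in\Delta^\circ$, then the local limit is
$\mu_{\nabla u(x)}$ by \cite{Agg}. Thus all points of differentiability
are now covered. In this generality one cannot say which rigid tilings
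appear, since the boundary can force a straight strip of rhombi to pass
through $p_k$ without affecting $u$. Proposition~\ref{prop:hex} shows
that differentiability cannot simply be dropped.

In Section~\ref{sec:outline} we deduce these results from two
propositions. Section~\ref{sec:known} collects the known theorems which
we use, together with some estimates obtained by superposing two
tilings. The first proposition, proved in Section~\ref{sec:beads}, is a
theorem of Mermin--Wagner type whose hypothesis involves a single line
of the limit shape. The second, proved in Section~\ref{sec:saddle}, says
that a saddle point which is seen at one scale leaves a trace at all
larger scales. It relies on the lemmas of Section~\ref{sec:aux}. We do
not obtain a list of the measures in case (iii). This and other open
questions are discussed in Section~\ref{sec:open}.

\section{Outline of proofs}\label{sec:outline}

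Let $\cE$ be the set of limit shapes defined on the whole plane, and let
$L_u$ be the liquid set of $u$ (see Section~\ref{sec:known}). A
\emph{saddle point} of $u$ is a point of $L_u$ at which $\det D^2u<0$.
The ray $x+te_i$, $t\ge0$, is \emph{ascending} if $u(x+te_i)=u(x)+t$ for
all $t\ge0$. The ray $x-te_i$ is \emph{descending} if $u(x-te_i)=u(x)-t$
for all $t\ge0$. Rays of either kind are called \emph{steep}. We write
$B_\rho$ for the open disc of radius $\rho$ about the origin, and
$a_k\ll b_k$ for $a_k/b_k\to0$.

\bigskip
{\sc Proof of Theorem~\ref{thm:main}}.
Any two height functions on $H_R$ with the same boundary values are
connected by flips \cite{Thu}. Hence, if $\mu$ is concentrated on rigid
tilings, then the tiling is tail measurable, and (ii) holds. If $\mu$ is
translation invariant and not concentrated on rigid tilings, then it is
ergodic and all three kinds of rhombi have positive density, so that (i)
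holds by Theorem~\ref{thm:known}(c). Assume from now on that $\mu$ has
neither property.

Let $f=\E(h-h(0))$, and let $\Omega$ be the compact set of blow-downs of
$f$. By Lemma~\ref{lem:loops}(a) and the Borel--Cantelli lemma,
$\Omega$ is almost surely the set of blow-downs of $h$. By
Lemma~\ref{lem:limits} we have $\Omega\subset\cE$. Let $u\in\Omega$, say
$f^{r_k}\to u$, where we may assume that $r_k\ll r_{k+1}$.

Since $\mu$ is extremal, there are $P_k\in\cM_{R_k}$ with $R_k\gg kr_k$
and $P_k\to\mu$, under which the mean of $h-h(0)$ is within $1$ of $f$
on $B_{kr_k}$. We apply Proposition~\ref{prop:MW} with the scales
$r_{k-K+1},\dots,r_k$. Its conclusion fails for $\mu$. Therefore
\begin{equation}\label{eq:rays}
\text{for each $i$, one of the rays from $0$ in the directions $\pm e_i$
is steep for $u$.}
\end{equation}
In particular, $\Omega$ contains no $\ell_s$ with $s\in\Delta^\circ$.

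Suppose that $u$ is not frozen. By Lemma~\ref{lem:flat}, its saddle
points form a nonempty open set. On this set the function
$u(x)-x\cdot\nabla u(x)$ has the gradient $-D^2u(x)\,x$, which is nonzero
for $x\ne0$. So we can choose a saddle point $x_0$ such that, with
$s=\nabla u(x_0)$, the level $c=u(x_0)-\ell_s(x_0)$ is not zero.
Replacing $f(x)$ by $-f(-x)$ if necessary, we assume $c>0$. Put
$w=f-\ell_s$.

By Proposition~\ref{prop:saddle} with $\ep=c/2$, there is $\kappa>0$
such that the following holds for every large $k$ and then every large
$\rho$. There are points $p_k,p_k'\in B_\rho$ with $w\ge\kappa\rho$
which can be joined within $B_\rho$ by a path in $\{w>cr_k/2\}$, but not
by a path in $\{w>3cr_k/2\}$. Take sufficiently many large indices $k$,
their number depending only on $\kappa$, and then one very large $\rho$.
By the pigeonhole principle, two of the indices, $k<l$, satisfy
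$|p_k-p_l|\le\kappa\rho/8$ and $|p_k'-p_l'|\le\kappa\rho/8$. As $w$ is
$4$-Lipschitz, we have $w\ge\kappa\rho/2$ on the segments $p_kp_l$ and
$p_l'p_k'$. Going by way of $p_l$ and $p_l'$, we join $p_k$ to $p_k'$ in
$\{w>cr_l/2\}\subset\{w>3cr_k/2\}$. This is a contradiction, so $u$ is
frozen.

By Lemma~\ref{lem:rays}, both an ascending and a descending ray start at
$0$. Together with \eqref{eq:rays}, this gives distinct $i,j,m$ such
that the rays in the directions $e_i,e_j,-e_m$, or those in the opposite
directions, are all steep. Consider the first case, the second being
symmetric. We have $u(te_i)-u(-te_m)=2t$. Hence $u$ increases at unit
rate along every path from $-te_m$ to $te_i$ which uses only the
directions $e_i$ and $e_m$. Thus $u=u^*$ on the sector between $e_i$ and
$-e_m$, and likewise on the sector between $e_j$ and $-e_m$.
\hfill\qed

\bigskip
{\sc Proof of Corollary~\ref{cor:AH}}.
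By the extremal decomposition, it suffices to show that in case (iii)
the flippable vertices almost surely have density zero. Almost surely,
all blow-downs are frozen elements of $\cE$. By
Theorem~\ref{thm:known}(a), the number of height functions on $H_R$
which agree with $h$ on $\partial H_R$ is then $e^{o(R^2)}$. If $H_R$
has $N$ flippable interior vertices, then at least $N/7$ of them are
pairwise nonadjacent, and these can be flipped independently. Hence
$N=o(R^2)$.
\hfill\qed

\bigskip
{\sc Proof of Proposition~\ref{prop:hex}}.
Orient the sides of the hexagon counterclockwise, and prolong each of
them forwards to a half-line. This divides the exterior into six sectors
of $60^\circ$. Tile each sector by rhombi whose sides are parallel to
its own. However the hexagon is tiled, every vertex outside its interior
lies on two collinear sides of rhombi, and so is not flippable. The
tilings obtained therefore form one finite class under flips, and hence
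under all finite modifications. The uniform distribution on such a class
is an extremal Gibbs measure. Its blow-down is $u^*$ by construction.
\hfill\qed

\bigskip
{\sc Proof of Theorem~\ref{thm:arctic}}.
Suppose that the theorem is false. Then there are $R_k\to\infty$,
$s_0\in\partial\Delta$, and $P_k\in\cM_{R_k}$ with boundary values
$\ell_{s_0}+o(R_k)$, such that $P_k$ converges weakly to a measure $\nu$
under which the origin is flippable with positive probability. Let $f_k$
be the mean of $h-h(0)$ under $P_k$. By Theorem~\ref{thm:known}(a) we
have $|f_k-\ell_{s_0}|\le\ep_kR_k$ on $H_{R_k}$, for some $\ep_k\to0$
with $\ep_kR_k\ge1$. So $f_k^{\rho_k}\to\ell_{s_0}$ whenever
$\ep_kR_k\ll\rho_k\ll R_k$. There is an $i$ with $s_0\cdot e_i<1$. Hence
Proposition~\ref{prop:MW} shows that $\nu$ is translation invariant. Its
mean height is some $\ell_s$, and $s\in\Delta^\circ$ because all three
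kinds of rhombi occur.

Put $R_k'=\sqrt{\ep_k}R_k$, and let $r_k'\le R_k'$ tend to infinity so
slowly that $f_k^{r_k'}\to\ell_s$. Let $\Omega$ be the compact set of
subsequential limits of $f_k^{\rho_k}$ with $r_k'\le\rho_k\le R_k'$. By
Lemma~\ref{lem:limits} we have $\Omega\subset\cE$, and
\begin{equation}\label{eq:slope}
u\in\Omega\text{ and }0\in L_u\quad\Longrightarrow\quad\nabla u(0)=s.
\end{equation}
Fix a positive $\theta<\operatorname{dist}(s,\partial\Delta)$. Let $r_k$
be the first $\rho\ge r_k'$ with $\sup_{B_1}|f_k^\rho-\ell_s|=\theta$.
Then $r_k'\ll r_k\le R_k'$, and along a subsequence
$f_k^{r_k}\to u\in\Omega$. We have $u\ne\ell_s$, and
$|u(x)-\ell_s(x)|\le\theta|x|$ on $B_1$. So no steep ray starts at $0$,
and Lemma~\ref{lem:rays} gives $0\in L_u$. By \eqref{eq:slope}, $u$ is
not linear. It follows that $r_k\ll R_k'$, and, by Lemma~\ref{lem:flat},
that $u$ has a saddle point. Since $\nabla u$ is locally injective
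there, we may choose one with a gradient $s'\ne s$. Again by
\eqref{eq:slope}, we have $\ell_{s'}\notin\Omega$.

Apply Proposition~\ref{prop:saddle} with $\rho=R_k'$. It gives two
points of $B_\rho$ at which $w_k=f_k-\ell_{s'}$ is at least
$\kappa\rho$, and between which every path in $B_\rho$ contains a point
with $w_k\le O(r_k)=o(\rho)$. But $w_k$ is within $o(\rho)$ of a linear
function on $B_\rho$, so the straight segment contains no such point.
\hfill\qed

\bigskip
{\sc Proof of Corollary~\ref{cor:arctic}}.
Let $R_k/k$ tend to zero sufficiently slowly. With probability tending
to one, the heights on $p_k+\partial H_{R_k}$ are then within $o(R_k)$
of an affine function with gradient $\nabla u(x)$. Conditioning on them,
we see from Theorem~\ref{thm:arctic} that $p_k$ is flippable with
probability tending to zero. The same applies to $p_k+p$ for every fixed
lattice vector $p$.
\hfill\qed

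\section{From rhombus tilings to limit shapes}\label{sec:known}

Let $\sigma(s)$ be the entropy per unit area of tilings with slope $s$
(see \cite{CKP,Gor}). It is continuous and concave on $\Delta$, and it
vanishes on $\partial\Delta$. In $\Delta^\circ$ it is positive and real
analytic, with negative definite Hessian $(\sigma_{ij})$. On a bounded
convex domain, $\int\sigma(\nabla u)$ has a unique maximizer among the
admissible functions with given boundary values \cite{CKP,DS}. We call
it a \emph{limit shape}, and we let $\cE$ be the set of functions on
$\R^2$ which are limit shapes on every such domain. By concavity,
admissible affine functions belong to $\cE$.

The \emph{liquid set} $L_u$ consists of the points near which $u$ is
$C^1$ with gradient in $\Delta^\circ$. By elliptic regularity, a limit
shape is real analytic on $L_u$, and there it satisfies
\begin{equation}\label{eq:EL}
\sum_{i,j}\sigma_{ij}(\nabla u)\,\partial_i\partial_ju=0.
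\end{equation}

We use three theorems without proof. Part (b) is needed only for
Theorem~\ref{thm:arctic} and its corollary.

\begin{thm}\label{thm:known}
{\rm (a) (\cite{CKP}; see also \cite{Gor}).} Let $P_k\in\cM_{R_k}$ with
$R_k\to\infty$, and suppose that the boundary values of
$h(R_k\,\cdot)/R_k$ converge uniformly. Then $h(R_k\,\cdot)/R_k$
converges in probability to the limit shape $u$ on $H_1$ with the
limiting boundary values. The logarithm of the number of height
functions is $R_k^2\big(\int_{H_1}\sigma(\nabla u)+o(1)\big)$.

{\rm (b) (\cite{Agg}).} If in addition $0\in L_u$, then $P_k$ converges
weakly to $\mu_{\nabla u(0)}$.

{\rm (c) (\cite{She}).} For $s\in\Delta^\circ$, the only ergodic
translation invariant Gibbs measure with mean height $\ell_s$ is
$\mu_s$.
\end{thm}

The arguments in the next lemma are of a familiar kind. Part (a) goes
back to \cite{CEP}, part (c) to \cite{She}, and part (d) to Laslier
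\cite{Las}.

\begin{lem}\label{lem:loops}
Let $P\in\cM_R$.
\begin{enumerate}
\item[(a)] If $p,q$ are vertices at graph distance $d$, then $h(p)-h(q)$
deviates from its mean by more than $3t$ with probability at most
$2e^{-t^2/(2d)}$. The same holds for extremal Gibbs measures.
\item[(b)] If $Z$ is the number of diagonals on a straight lattice
segment, then $P(Z=0)\le e^{-\E Z}$.
\item[(c)] The law of $h(0)$ is log-concave on a coset of $3\Z$.
\item[(d)] If $A$ is an event which depends on finitely many edges, and
$A'$ is its translate by $e_i$, then
$|P(A)-P(A')|\le C_A\max_jP(h(0)=j)$ for large $R$.
\end{enumerate}
\end{lem}

\begin{proof}
Regard tilings as perfect matchings of the dual graph. The superposition
of two of them consists of doubled edges and disjoint loops. The
difference of the height functions jumps by $3$ across each loop, and is
otherwise constant. For two independent samples, exchanging the
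matchings along a loop preserves the probability and reverses the jump.

Condition on the status (diagonal or not) of some edges, and let $g$ be
an edge whose status is still random. Take one sample in which $g$ is a
diagonal, and an independent one in which it is not. All loops except
the one crossing $g$ can be reversed. So the two conditional means of
$h(p)-h(q)$ differ by at most $3$. Revealing the edges of a path from
$p$ to $q$ one at a time, we obtain (a) from Azuma's inequality. It
passes to weak limits, and so to extremal Gibbs measures.

For (b), assume that $P(Z=0)>0$. Let $z_j$ be the mean of $Z$, and
$\pi_j$ the probability that the $(j+1)$-st edge is a diagonal, both
given that none of the first $j$ edges is one. Up to a constant, $3Z$ is
a height difference. So the preceding paragraph gives
$z_j-z_{j+1}\le\pi_j$. Hence $\E Z\le\sum\pi_j$, while
$P(Z=0)=\prod(1-\pi_j)$.

For (c), take independent samples $h,h'$ and condition on the unoriented
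superposition. Then $h(0)+h'(0)$ is fixed, and $(h(0)-h'(0))/3$ is a sum
of independent signs. Therefore the law of $h(0)$ has no gaps, and
$P(h(0)=j)^2\ge P(h(0)=j-3)\,P(h(0)=j+3)$.

For (d), superpose $h$ and $h''=h'(\cdot-e_i)$ on $H_R\cap(H_R+e_i)$. On
the boundary of this set we have $|h-h''|\le2$. Besides loops there are
now paths which end on the boundary, and $|h-h''|\le2$ on both sides of
such a path. If one of them crosses an edge on which $A$ depends, then
$|h(0)-h''(0)|$ is at most a constant depending on $A$. By independence,
this has probability at most $C_A\max_jP(h(0)=j)$. Otherwise, reversing
all loops interchanges the two tilings on the edges on which $A$
depends.
\end{proof}

\begin{lem}\label{lem:limits}
Let $P_k\in\cM_{R_k}$ and $1\ll\rho_k\ll R_k$, or let all $P_k$ equal one
extremal Gibbs measure and $\rho_k\to\infty$. Suppose that the mean
heights satisfy $f_k^{\rho_k}\to u$. Then $u\in\cE$. If $0\in L_u$, then
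$P_k\to\mu_{\nabla u(0)}$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:loops}(a), $h^{\rho_k}\to u$ in probability. For fixed
$t>0$, condition on the heights outside the interior of
$H_{\lfloor t\rho_k\rfloor}$, and apply Theorem~\ref{thm:known}(a) and
(b).
\end{proof}

\section{Sliding rhombi}\label{sec:beads}

The proof below has the form of the Mermin--Wagner argument \cite{MW}.
The role of the continuous symmetry is played by sliding a rhombus along
a lattice line. These moves, and the cancellations in Steps~1 and~2,
underlie the dynamics studied in \cite{LRS,BF,Ton}. The main point is
Step~3, which bounds the mean square length of a slide using only
macroscopic information.

\begin{prop}\label{prop:MW}
Let $u$ be an admissible function with $u(0)=0$ such that, for some $i$,
neither of the rays from $0$ in the directions $\pm e_i$ is steep. Let
$P_k\in\cM_{R_k}$ have mean height $f_k$ and converge weakly to $\nu$.
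Suppose that for every $K$ there are scales
$1\ll\rho_{k,1}\ll\dots\ll\rho_{k,K}\ll R_k$ with
$f_k^{\rho_{k,j}}\to u$ for each $j$. Then $\nu$ is translation
invariant or is concentrated on rigid tilings.
\end{prop}

\begin{proof}
Assume that $\nu$ is not translation invariant. By
Lemma~\ref{lem:loops}(d), the largest atom of $h(0)$ under $P_k$ has
mass bounded away from zero. We add a constant to the boundary values so
that this atom is at $0$. By Lemma~\ref{lem:loops}(c), $h(0)$ then has
exponential tails, uniformly in $k$. We must show that the probability
that a given vertex is flippable tends to zero. Below, $k$ is large, and
the constants $C$, $c$ and those in $O(\cdot)$ depend only on $u$.

\newstep{Step 1. Beads}
Take $e=e_i$ to be horizontal. Write vertices as $p=(x,y)$, where
$y\in\Z$ is the number of the row and $x\in\Z+y/2$ is the abscissa. Put
$a=(\frac12,1)$ and $a'=(\frac12,-1)$, so that $a+a'=e$. Let
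$n(p)=(x-h(p))/3$. Tilings correspond to the functions $n$ whose
increments are $0$ or $1$ along $e$, and $\pm\frac12$ along $a$ and
$a'$.

A horizontal edge is a diagonal precisely if $n$ increases along it. We
then call it a \emph{bead}. If it lies in row $y$, and $n$ passes from
$m-\frac12$ to $m+\frac12$, then we give it the label $v=(y,m)$, and we
denote the abscissa of its midpoint by $X(v)$. The \emph{neighbours} of
$v$ are the four beads $(y\pm1,m\pm\frac12)$. When they exist and lie
well inside $H_{R_k}$, the bead $v$ can be slid to the right by up to
$r^+(v)$ steps and to the left by up to $r^-(v)$ steps, where
\begin{align*}
r^+(v)&=\min_\pm X(y\pm1,m+\tfrac12)-X(v)-\tfrac12,\\
r^-(v)&=X(v)-\max_\pm X(y\pm1,m-\tfrac12)-\tfrac12.
\end{align*}
A slide changes $n$ only at the vertices which the bead passes. All
positions in this range are equally likely. Hence $\xi_v=r^+(v)-r^-(v)$
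is orthogonal to every function which is invariant under sliding $v$.

If $v'$ is neither $v$ nor a neighbour of $v$, then $\xi_{v'}$ is such a
function. Moreover,
\begin{equation}\label{eq:cancel}
\xi_v+\sum_{v'\sim v}\xi_{v'}\quad\text{is invariant under sliding $v$.}
\end{equation}
Indeed, adding a minimum to a maximum, we get
$$r^+(y',m-\tfrac12)-r^-(y',m+\tfrac12)
=\sum_\pm X(y'\pm1,m)-\sum_\pm X(y',m\pm\tfrac12).$$
So a step of $v$ to the right raises by $1$ the sum of $\xi_{v'}$ over
the two neighbours in each of the rows $y'=y\pm1$, while it lowers
$\xi_v$ by $2$.

\newstep{Step 2. A conservation law}
The function $\lambda(t)=(t-u(te))/3$ is continuous and nondecreasing.
By hypothesis it takes both signs. Choose $\delta>0$ and
$t_{-3}<t_{-2}<0<t_2<t_3$ with $\lambda(t_j)=j\delta$. Let $\rho$ be one
of the scales $\rho_{k,j}$, and call $W=[t_{-2}\rho,t_2\rho]$ the
\emph{window}. Put $\bar n=\E n$. For $|y|\le\delta\rho/2$ we have
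\begin{equation}\label{eq:mean}
|\bar n(t_j\rho,y)-j\delta\rho|\le\delta\rho/4+o(\rho)
\qquad(j=\pm2,\pm3).
\end{equation}
For $|y|\le\delta\rho/3$, let $G_y$ be the event that row $y+1$ has at
least five beads in each of the intervals $[t_{-3}\rho,t_{-2}\rho]$ and
$[t_2\rho,t_3\rho]$. This event is invariant under slides in row $y$. By
\eqref{eq:mean} and Lemma~\ref{lem:loops}(a), it fails with probability
$O(e^{-c\rho})$.

Let $p$ be a vertex of row $y$ within distance $2$ of the window. On
$G_y$ there are beads on both sides of $p$, and the ranges of the two
nearest ones lie in $[t_{-3}\rho,t_3\rho]$. Let $J(p)$ be the number of
positions to the right of $p$ to which the nearest bead on the left of
$p$ can be slid. Put $\Phi(p)=\E[J(p)\one_{G_y}]$. We claim that, for $p$
in the window,
\begin{equation}\label{eq:law}
\Phi(p+e)-\Phi(p)=\bar n(p+a)+\bar n(p+a')-\bar n(p)-\bar n(p+e)
+O(e^{-c\rho}).
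\end{equation}

Let $g$ be the edge from $p$ to $p+e$. Let $A^-$ be the event that $g$
is not a bead and the nearest bead on its left can be slid to $g$.
Define $A^+$ likewise with the nearest bead on its right. If $g$ is a
bead $v$, then $J(p+e)-J(p)=r^+(v)$. Otherwise this difference is
$-\one_{A^-}$. Sliding is a bijection from the pairs consisting of a
tiling with a bead at $g$ and a position to the right which this bead
can reach, onto the tilings in $A^+$. Therefore
$$\Phi(p+e)-\Phi(p)=\E[(\one_{A^+}-\one_{A^-})\one_{G_y}].$$
Now $A^\pm$ occurs precisely if $n(p+e)=n(p)$ and
$n(p+a)=n(p+a')=n(p)\pm\frac12$. Hence
$\one_{A^+}-\one_{A^-}=n(p+a)+n(p+a')-n(p)-n(p+e)$ in all cases, which
proves \eqref{eq:law}.

\newstep{Step 3. The function $\Phi$ is bounded on average}
Write $\partial F(p)=F(p)-F(p-e)$. If $J(p)\ge t$, then there is no bead
between $p$ and $p+te$. By Lemma~\ref{lem:loops}(b),
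$$\Phi(p)\le\sum_q e^{\bar n(p)-\bar n(q)},$$
where $q$ runs through the vertices of the same row from $p$ up to the
abscissa $t_3\rho+1$. Since $0\le\partial\bar n\le1$, we have
$e^{\bar n}\,\partial\bar n\le3\,\partial e^{\bar n}$. Summing first
over $p$, we obtain a telescoping sum. Thus, in each row,
\begin{equation}\label{eq:weighted}
\sum_p\Phi(p)\,\partial\bar n(p)\le C\rho,
\end{equation}
the sum being over the vertices within distance $1$ of the window.

We use \eqref{eq:law} to remove the weight $\partial\bar n$. Let $T$
denote truncation of real numbers to $[-\delta\rho,\delta\rho]$. Let $b$
be the increasing affine map from $W$ onto this interval. Let
$\varphi(y)\in[0,1]$ be $O(1/\rho)$-Lipschitz, equal to $1$ for
$|y|\le\delta\rho/4$, and equal to $0$ for $|y|\ge\delta\rho/3$. Put
$$\chi(p)=\varphi(y)\big(T(b(x))-T(\bar n(p))\big).$$
By \eqref{eq:mean}, $\chi$ vanishes outside the window. It is $O(\rho)$,
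and its increments along edges are $O(1)$.

Multiply \eqref{eq:law} by $\chi(p)$ and sum over $p$. The main term on
the right is the difference of the values of the bounded function
$\bar n(\cdot+a)-\bar n$ at $p$ and at $p+a'$. So summation by parts on
both sides gives $\sum_p\Phi(p)\,\partial\chi(p)=O(\rho^2)$. Since
$0\le\partial T(\bar n)\le\partial\bar n$, we conclude from
\eqref{eq:weighted} that
$\sum_p\varphi\,\Phi\,\partial T(b)=O(\rho^2)$. Here $\partial T(b)$ is
nonnegative, and it equals $2\delta/(t_2-t_{-2})$ inside the window.
Hence
\begin{equation}\label{eq:apriori}
\sum_{|y|\le\delta\rho/4}\ \ \sum_{x:\ x-1,\,x\in W}\Phi(x,y)\le C\rho^2.
\end{equation}

\newstep{Step 4. One random variable for each scale}
Let $G$ be the event that all beads $(y,m)$ with $|y|\le\delta\rho/4$
and $|m|\le\delta\rho$ exist and lie in the window. By \eqref{eq:mean},
Lemma~\ref{lem:loops}(a) and the tightness of $h(0)$, its probability
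tends to one. Let $V$ be the set of labels with
$|y|,|m|\le\delta\rho/5$. The event $G$ is invariant under sliding any
$v\in V$. So $r^+(v)$ and $r^-(v)$ have the same law on $G$, and
$\E[\one_G\xi_v^2]\le2\,\E[\one_Gr^+(v)^2]$. The bead $v$ contributes
$r^+(v)(r^+(v)+1)/2$ to $\sum_pJ(p)$. On $G$ we have $r^+(v)=O(\rho)$,
so the events $G\setminus G_y$ are negligible. Thus \eqref{eq:apriori}
gives
\begin{equation}\label{eq:xi}
\sum_{v\in V}\E[\one_G\xi_v^2]\le C\rho^2.
\end{equation}

Let $\psi$ be an $O(1/\rho)$-Lipschitz function of the label which is
$1$ if $\max(|y|,|m|)\le\delta\rho/20$, and $0$ if
$\max(|y|,|m|)\ge\delta\rho/10$. Define
$$Y=\one_G\sum_v\psi(v)\,\xi_v.$$
Put $\gamma_{vv'}=\E[\one_G\xi_v\xi_{v'}]$. By Step~1 this vanishes
unless $v,v'$ are equal or neighbours, and \eqref{eq:cancel} gives
$\sum_{v'}\gamma_{vv'}=0$ for $v$ in the support of $\psi$. Summing over
unordered pairs of neighbours and using \eqref{eq:xi}, we find
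\begin{equation}\label{eq:Y}
\E Y^2=-\sum_{v\sim v'}\gamma_{vv'}\,(\psi(v)-\psi(v'))^2\le C.
\end{equation}

\newstep{Step 5. There are no flips}
Let $Y_1,\dots,Y_K$ be the variables which belong to the scales
$\rho_{k,1},\dots,\rho_{k,K}$. Let $j<l$, and let $\xi_v$ be one of the
terms of $Y_j$. The function $\psi$ of the scale $\rho_{k,l}$ equals $1$
at $v$ and at its neighbours. By \eqref{eq:cancel}, $Y_l$ is therefore
invariant under sliding $v$. Hence $Y_1,\dots,Y_K$ are orthogonal.

Suppose that a vertex $p$ is flippable with positive $\nu$-probability.
A flip at $p$ slides a bead across $p$. Since $n(p)$ is tight, there are
a label $v=(y,m)$ and a number $\pi_0>0$ such that, along a subsequence,
the bead $v$ can be slid across $p$ with probability at least $\pi_0$.
Let $F$ be the indicator of the event $n(p)>m$. It is invariant under
sliding any other bead, so $\E[FY_j]=\E[F\one_G\xi_v]$, with $G$
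belonging to the scale $\rho_{k,j}$.

If the range of $v$ has $\alpha$ positions to the left of $p$ and
$\beta$ positions to the right, then the average of $F\xi_v$ over this
range is $\alpha\beta/(\alpha+\beta)$. This is nonnegative, and it is at
least $\frac12$ if $\alpha,\beta\ge1$. Therefore
$\E[FY_j]\ge\pi_0/2-o(1)$ for every $j$. Bessel's inequality and
\eqref{eq:Y} now give $K\pi_0^2/4\le C$. Since $K$ is arbitrary, this is
a contradiction.
\end{proof}

\section{Saddle points of limit shapes}\label{sec:saddle}

Throughout this section, $s\in\Delta^\circ$, and $\Omega\subset\cE$ is a
compact set of functions vanishing at $0$, with $\ell_s\notin\Omega$.
The first lemma is proved by the method of sliding paraboloids (see
\cite{Sav}).

\begin{lem}\label{lem:growth}
There is $\eta>0$ with the following property. Let $u\in\Omega$,
$c\in\R$ and $v=\pm(u-\ell_s-c)$, and let $x_0\in B_1$ satisfy
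$v(x_0)>0$. Then the component $A$ of $x_0$ in $\{v>0\}\cap B_4$
contains a point at which $v\ge\min(8v(x_0),\eta)$.
\end{lem}

\begin{proof}
Suppose that the assertion fails for a small $\eta$. Then $M=\sup_Av$
satisfies $M\le8v(x_0)$ and $M\le\eta$. For $|z-x_0|\le\frac14$, let $x$
maximize $v(x)-M|x-z|^2$ over the closure of $A$. The maximum is at
least $M/8-M/16>0$. Hence $v(x)>0$ and $|x-z|<1$, so that $x\in A$.

At $x$, the function $u$ is touched from one side by a quadratic
function whose gradient is within $2\eta$ of $s$. By
Lemma~\ref{lem:touch} we have $x\in L_u$. The eigenvalues of $D^2v(x)$
are at most $2M$. By \eqref{eq:EL} they are then at least $-CM$, where
$C$ depends only on $s$. So the map $x\mapsto x-\nabla v(x)/(2M)$, which
is smooth on $L_u$, has bounded Jacobian on the set of all these
maximizers. It maps this set onto the disc $|z-x_0|\le\frac14$. By the
area formula, the area of $A$ is at least a positive constant depending
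only on $s$.

If this happens for a sequence $\eta\to0$, then compactness gives
$u\in\Omega$ such that $u-\ell_s$ is constant on a set of positive area.
At almost every point of this set, $u$ is differentiable with gradient
$s$, and so the point is in $L_u$ by Lemma~\ref{lem:rays}. By
analyticity, $u-\ell_s$ is constant on an open set.
Lemma~\ref{lem:flat} gives $u=\ell_s$, which is excluded.
\end{proof}

\begin{prop}\label{prop:saddle}
There is $\kappa>0$ with the following property. Let $f_k$ be admissible
functions with $f_k(0)=0$, and let $r_k\le R_k\le\infty$ be such that
\begin{equation}\label{eq:near}
\sup_{r_k\le\rho\le R_k}\ \min_{u\in\Omega}\ \sup_{B_4}|f_k^\rho-u|
\longrightarrow0.
\end{equation}
Suppose that $f_k^{r_k}\to u$, where $u$ has a saddle point $x_0$ with
gradient $s$. Put $c=u(x_0)-\ell_s(x_0)$ and $w_k=f_k-\ell_s$. Then for
every $\ep>0$ there is $C$ such that, for large $k$ and all finite
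$\rho\in[Cr_k,R_k]$, there are two points of $B_\rho$ with
$w_k\ge\kappa\rho$ which can be joined within $B_\rho$ by a path in
$\{w_k>(c-\ep)r_k\}$, but not by a path in $\{w_k>(c+\ep)r_k\}$.
\end{prop}

\begin{proof}
We take $\kappa=\eta/20$, and we may assume that $\ep$ is small. Put
$c_\pm=(c\pm\ep)r_k$.

\newstep{Step 1. Two crossing segments}
Take two short segments centered at $x_0$, along the eigenvectors of
$D^2u(x_0)$. On one of them $u-\ell_s$ is at least $c$, and it is at
least $c+3\ep$ at the ends. On the other it is at most $c$, and it is at
most $c-3\ep$ at the ends. Dilating them by $r_k$, we obtain segments
$\gamma$ and $\gamma'$ in a disc $B_{\rho_0}$, where $\rho_0=C_0r_k$ and
$C_0\ge1$. For large $k$,
\begin{equation}\label{eq:cross}
w_k>c_-\text{ on }\gamma,\qquad w_k<c_+\text{ on }\gamma'.
\end{equation}
With $\tau_0=\min(\ep/C_0,\eta/4)$, we have $w_k\ge c_++\tau_0\rho_0$ at
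the ends of $\gamma$, and $w_k\le c_--\tau_0\rho_0$ at the ends of
$\gamma'$.

\newstep{Step 2. Prolonging the ends}
Suppose that $r_k\le\rho\le R_k$, $x\in B_\rho$, and
$w_k(x)\ge c_++\tau\rho$ with $\tau\ge\tau_0$. By \eqref{eq:near}, some
$\tilde u\in\Omega$ is within $\tau_0/16$ of $f_k^\rho$ on $B_4$. Put
$v=\tilde u-\ell_s-c_+/\rho-\tau_0/16$. Then $v(x/\rho)\ge7\tau/8$, and
$w_k(\rho\,\cdot)-c_+\ge\rho v$ on $B_4$. By Lemma~\ref{lem:growth},
there is a path in $\{w_k>c_+\}\cap B_{4\rho}$ from $x$ to a point at
which
$$w_k\ge c_++\min(7\tau/4,\eta/4)\cdot4\rho.$$
We iterate this at the scales $4^j\rho_0$. After a bounded number of
steps, $\tau$ reaches $\eta/4$ and stays there. The ends of $\gamma'$
are prolonged in the same way, within $\{w_k<c_-\}$.

Now let $Cr_k\le\rho\le R_k$ with $C$ large, so that in particular
$|c_\pm|\le\kappa\rho/4$. Stop at the last scale $4^j\rho_0\le\rho$. The
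prolonged paths lie in $B_\rho$ and still satisfy \eqref{eq:cross}. At
the ends of $\gamma$ we have $w_k\ge c_++\eta\rho/16\ge\kappa\rho$, and
at the ends of $\gamma'$ we have $w_k\le-\kappa\rho$. By
\eqref{eq:cross}, the new pieces of either path avoid the other path. So
the two paths still meet exactly once, and transversally.

\newstep{Step 3. The ends of $\gamma$ are the required points}
They are joined by $\gamma$ in $\{w_k>c_-\}$. Suppose that they are also
joined by a path in $\{w_k>c_+\}\cap B_\rho$. Together with $\gamma$,
this path forms a closed curve $\Gamma$ which $\gamma'$ crosses exactly
once. So $\Gamma$ has nonzero winding number about one end $q$ of
$\gamma'$. Then $q$ lies in a bounded component of the complement of
$\Gamma$, and this component is contained in $B_\rho$. By
\eqref{eq:near} and Lemma~\ref{lem:comp}, we get
$w_k(q)\ge\min_\Gamma w_k-o(\rho)\ge-\kappa\rho/4-o(\rho)$. This
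contradicts $w_k(q)\le-\kappa\rho$.
\end{proof}

\section{Auxiliary lemmas}\label{sec:aux}

\begin{lem}\label{lem:comp}
If $u,v$ are limit shapes on a bounded convex domain and $O$ is an open
subset, then $\sup_O(u-v)\le\max_{\partial O}(u-v)$. The set $\cE$ is
closed.
\end{lem}

\begin{proof}
Add a constant to $v$ so that the right-hand side is zero. Replacing $u$
and $v$ in $O$ by $\min(u,v)$ and $\max(u,v)$ preserves their boundary
values and the sum of their entropies. By uniqueness, nothing has
changed. In particular, limit shapes depend continuously on their
boundary values, which gives the second assertion.
\end{proof}

Put $N(x)=\max_{s\in\Delta}s\cdot x$, so that
$N(\alpha e_i+\beta e_j)=\alpha+\beta$ for $\alpha,\beta\ge0$. The least
and the greatest admissible function on a disc $B$ which agree with $u$
on $\partial B$ are the \emph{obstacles}
$$u_-(x)=\max_{z\in\partial B}\big(u(z)-N(z-x)\big),\qquad
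u_+(x)=\min_{z\in\partial B}\big(u(z)+N(x-z)\big).$$
We use the theorem of De Silva and Savin \cite{DS} that \emph{a limit
shape $u$ on $B$ is $C^1$ on the open set $\{u_-<u<u_+\}$}.

\begin{lem}\label{lem:rays}
Let $u\in\cE$. If no steep ray starts at $x$, then $u$ is $C^1$ near
$x$. In particular, if $u$ is differentiable at $x$ with
$\nabla u(x)\in\Delta^\circ$, then $x\in L_u$. If $u$ is frozen, then an
ascending and a descending ray start at every point.
\end{lem}

\begin{proof}
Consider the disc of radius $R$ about $x$. If $u(x)=u_-(x)$, then
$u(z)-u(x)=\alpha+\beta$ for some $z=x+\alpha e_i+\beta e_j$ with
$\alpha\ge R/2$ and $\beta\ge0$. This forces $u(x+te_i)=u(x)+t$ for
$0\le t\le\alpha$. If this happens for arbitrarily large $R$, then there
is an ascending ray. In the same way, $u(x)=u_+(x)$ leads to a
descending ray. So the first assertion follows from \cite{DS}. The
second is a special case, since a steep ray is incompatible with a
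gradient in $\Delta^\circ$. If $u$ is frozen, then the maximal entropy
in each disc is zero. Then $u_-$ and $u_+$ are maximizers too, and
uniqueness gives $u_-=u=u_+$.
\end{proof}

\begin{lem}\label{lem:touch}
If $u\in\cE$ is touched at $x$, locally from above or from below, by a
$C^1$ function whose gradient $s$ at $x$ lies in $\Delta^\circ$, then
$x\in L_u$.
\end{lem}

\begin{proof}
We may assume that $x=0$ and that $u$ is touched from above. Let $v$ be
a limit of $u^\rho$ along a sequence $\rho\to0$. Then $v\in\cE$,
$v\le\ell_s$ and $v(0)=0$. Suppose that $v(z)<\ell_s(z)$ for some $z$.
On the circle about $0$ through $z$, choose a smooth function
$\varphi\ge0$, not identically zero, with $v\le\ell_s-\varphi$. For
small $t>0$, the implicit function theorem gives a solution $w$ of
\eqref{eq:EL} in the disc, close to $\ell_s$ in $C^2$, with the boundary
values $\ell_s-t\varphi$. By concavity, $w$ is a limit shape. So
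$v(0)\le w(0)$ by Lemma~\ref{lem:comp}, while $w(0)<0$ by the classical
strong maximum principle. This contradiction shows that $v=\ell_s$.
Hence $u$ is differentiable at $0$ with gradient $s$, and
Lemma~\ref{lem:rays} applies.
\end{proof}

\begin{lem}\label{lem:flat}
If $u\in\cE$ agrees on a nonempty open set with an affine function
$\ell$ whose gradient lies in $\Delta^\circ$, then $u=\ell$.
Consequently, every $u\in\cE$ is affine, or is frozen, or has a saddle
point.
\end{lem}

\begin{proof}
Let $F$ be the interior of $\{u=\ell\}$, and suppose that $\partial F$
is nonempty. By analyticity, $\partial F$ does not meet $L_u$. If $u$
were $C^1$ near a point of $\partial F$, then this point would be in
$L_u$. So, by Lemma~\ref{lem:rays}, a steep ray starts at every point of
$\partial F$. For each of the six directions, the starting points of
steep rays form a closed set. By Baire's theorem, there is an open disc
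$O$ meeting $\partial F$ such that one direction serves for all points
of $O\cap\partial F$. By symmetry we take this direction to be $e_1$.

Choose an open disc $B\subset F$ whose boundary contains a point
$x\in O\cap\partial F$. The Lipschitz function $u-\ell$ grows linearly
along the ray $x+te_1$, so it is positive in an open cone around this
ray. Hence $e_1$ points strictly out of $B$ at $x$. For every $z$ close
to $x$, we thus have $z-te_1\in B$ for some small $t\ge0$. If
$z\notin F$, then the segment between these two points meets
$O\cap\partial F$. So $z$ lies on an ascending ray from a point where
$u=\ell$. This shows that $u\ge\ell$ near $x$. By Lemma~\ref{lem:touch}
we get $x\in L_u$, a contradiction.

If $u$ is not frozen, then $L_u$ is nonempty by Lemma~\ref{lem:rays}. If
$u$ is not affine either, then $D^2u\ne0$ at some point of $L_u$, by
what we have just proved. By \eqref{eq:EL}, this is a saddle point.
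\end{proof}

\section{Concluding comments and open problems}\label{sec:open}

(1) It remains to parametrize the measures in case (iii) of
Theorem~\ref{thm:main}. The answer cannot be short. Besides the hexagons
of Proposition~\ref{prop:hex}, there are the measures on tilings of a
half-plane which belong to the extreme characters of $U(\infty)$ (see
\cite{BO}). They depend on infinitely many parameters, and they extend
to the plane if the other half-plane is filled with translates of one
rhombus.

\smallskip
(2) Can ``two adjacent sectors'' be replaced by ``three consecutive
sectors''? The test case is a blow-down which consists of two flat
half-planes meeting along a lattice line. It has a steep ray parallel to
each $e_i$, so Proposition~\ref{prop:MW} does not apply. We expect that
it belongs only to rigid tilings, but we have no proof.

\smallskip
(3) Is there an analogue of Theorem~\ref{thm:main} for domino tilings,
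or for all periodic bipartite dimer models in the plane?
Section~\ref{sec:saddle} uses only general properties of limit shapes.
Section~\ref{sec:beads}, on the other hand, rests on the identities
\eqref{eq:cancel} and \eqref{eq:law}, which are special to rhombi. In
models with a gaseous phase \cite{KOS}, the height has bounded variance
although flips occur, so a different argument is needed there.

\end{document}
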